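\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CUT}{\mathrm{CUT}}
\newcommand{\CONN}{\mathrm{CONN}}
\newcommand{\CLIQUE}{\mathrm{CLIQUE}}

\title{Complexity of minimum cut\\ for monotone circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of deciding, with a monotone circuit, whether every cut of an undirected graph has at least $k$ edges. If only the cuts separating two given vertices are considered, known lower bounds for matching imply that size $2^{n^{\Omega(1)}}$ is necessary. We show that the global problem has monotone circuits of polynomial size, for every $k$ and for arbitrary edge weights. For unit weights the construction also gives perfect secret sharing schemes for $k$-edge-connectivity with shares of polynomial size.

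We then turn to hedgegraphs, a generalization of hypergraphs in which one variable controls an arbitrary set of edges. For $n$ vertices and $m$ variables we construct monotone circuits of size $m^{O(\log n)}$, and we prove a matching lower bound $m^{\Omega(\log n)}$ whenever $\log^7 n\le m\le n^{O(1)}$.
\end{abstract}

\section{Introduction}

A monotone circuit computes a Boolean function using only the gates $\land$ and $\lor$. Many basic graph problems are monotone, and for each of them one can ask whether negations are needed to solve it efficiently. This is one of the few settings in which such questions have unconditional answers. Razborov~\cite{raz85a} proved that the clique function has no monotone circuits of polynomial size, and his bound was strengthened in~\cite{ab87,ckr22,bm25}.

The same can happen for problems in $\mathsf P$. Razborov~\cite{raz85b} showed that bipartite perfect matching needs monotone circuits of size $n^{\Omega(\log n)}$. Recently Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{cgrss25} improved this to $2^{n^{1/3-o(1)}}$. Their bound applies to every monotone circuit on subgraphs of $K_{n,n}$ that accepts all perfect matchings and rejects all graphs formed by the monochromatic edges of a two-coloring with odd color classes.

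It follows that the minimum $s$--$t$ cut problem is hard as well, even for undirected graphs. Indeed, join $s$ to the left side $L$ of $K_{n,n}$ and $t$ to the right side $L'$. A perfect matching then gives $n$ edge-disjoint $s$--$t$ paths. In a rejected graph, some color class $C$ has $|C\cap L|>|C\cap L'|$, and only $n-|C\cap L|+|C\cap L'|<n$ edges leave $\{s\}\cup C$.

This leaves the \emph{global} minimum cut problem: is a given graph $k$-edge-connected? For $k=1$ this is connectivity, which has small monotone circuits. For general $k$ one can try all ways of deleting $k-1$ edges, or all $2^{n-1}-1$ cuts, but both circuits have exponential size once $k$ is linear in $n$. The reduction to $s$--$t$ cuts is ruled out by the lower bound above. The algorithms that avoid flows, such as those of Nagamochi and Ibaraki~\cite{ni92} and of Karger and Stein~\cite{ks96}, choose the edges to contract in a way that is not monotone in the input. We have not seen the monotone complexity of this problem discussed in the literature, and we know of no earlier subexponential upper bound that holds for all $k$.

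The same question can be asked for \emph{hedge connectivity}, also called global label cut, where edges are removed in groups. Ghaffari, Karger and Panigrahi~\cite{gkp17} gave a randomized quasipolynomial algorithm for this problem. Jaffke, Lima, Masa\v{r}\'ik, Pilipczuk and Souza~\cite{jlmps23} showed that, under the Exponential Time Hypothesis, it cannot be solved in time $(nm)^{o(\log n/(\log\log n)^2)}$, where $m$ is the number of groups. Neither statement bounds the size of monotone circuits.

\subsection{Our results}

We determine the monotone complexity of both problems up to a constant factor in the exponent. It is convenient to define them together.

\begin{definition}
A \emph{hedgegraph} $\G=(V,E)$ consists of $n\ge2$ vertices and $m\ge2$ \emph{hedges}. Each hedge is a set of pairs of vertices, and repeated hedges are allowed. We call $\G$ a \emph{graph} if every hedge is a single pair, and a \emph{hypergraph} if every hedge is a clique.

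A \emph{cut} is a set $S$ with $\emptyset\ne S\subsetneq V$. A hedge \emph{crosses} $S$ if it contains a pair with exactly one end in $S$. We write $\delta(S)$ for the set of hedges crossing $S$.
\end{definition}

\begin{definition}
Fix a hedgegraph $\G$ and positive weights $(w_e)_{e\in E}$, which are all equal to $1$ unless stated otherwise. For $X\subseteq E$ let
\[
\lambda(X):=\min_{S}\ w(X\cap\delta(S)),
\]
where $S$ ranges over all cuts. For $k>0$, the monotone function $\CUT_{\G,k}:\{0,1\}^E\to\{0,1\}$ accepts $X$ if and only if $\lambda(X)\ge k$.
\end{definition}

When $\G=K_n$, this function tests whether the input graph is $k$-edge-connected. We write $\kappa(X)$ for the number of components of the graph on $V$ formed by all pairs in the hedges of $X$, and $\CONN(X)$ for the indicator of $\kappa(X)=1$. Circuits have fan-in two and may use the constants $0$ and $1$. The function $\log$ has base two.

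Our main result is the following.

\begin{theorem}\label{thm:graph}
For every graph $\G$ with arbitrary positive weights, and every $k$, the function $\CUT_{\G,k}$ has a monotone circuit of size $(mn)^{O(1)}$. For unit weights the circuit has depth $O(\log m+\log^2 n)$.
\end{theorem}

The circuit consists of two layers of threshold gates applied to instances of connectivity. This form has a consequence for secret sharing that a general monotone circuit would not give.

\begin{corollary}\label{cor:span}
For every graph $\G$ with unit weights, and every $k$, the function $\CUT_{\G,k}$ has a monotone span program of size $(mn)^{O(1)}$ over every field. Hence a secret bit can be shared among the edges of $\G$, with perfect privacy and shares of polynomial size, so that exactly the $k$-edge-connected spanning subgraphs can recover it.
\end{corollary}

For hedgegraphs the answer is quasipolynomial.

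\begin{theorem}\label{thm:hedge-ub}
For every hedgegraph $\G$ with unit weights, and every $k$, the function $\CUT_{\G,k}$ has a monotone circuit of size $m^{O(\log n)}$.
\end{theorem}

\begin{theorem}\label{thm:hedge-lb}
Let $n$ be sufficiently large and let $\log^7 n\le m\le\sqrt n$. There are a hedgegraph $\G$, with at most $n$ vertices and at most $m$ hedges, and an integer $k$ such that every monotone circuit for $\CUT_{\G,k}$ has size $m^{\Omega(\log n)}$.
\end{theorem}

Using only $\lfloor\sqrt n\rfloor$ of the hedges extends Theorem~\ref{thm:hedge-lb} to all $m\le n^{C}$, with a constant in the exponent depending on $C$.

Two questions remain open. Our upper bounds fix random choices nonuniformly, and we do not give a deterministic procedure for finding them. For hypergraphs, Theorem~\ref{thm:hedge-ub} gives size $m^{O(\log n)}$, and we do not know whether polynomial size is possible.

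\subsection{Sampling and thresholds}

A natural monotone test keeps a random sample of the input edges and checks whether the sample is connected. If there is a cut with fewer than $k$ edges, then at sampling rate about $(\log n)/k$ the sample misses this cut with inverse polynomial probability. However, a $k$-edge-connected graph can have many cuts with exactly $k$ edges, so its sample may be disconnected with even larger probability. This test can only approximate the minimum cut.

We use a fact from the theory of network reliability~\cite{lp72,karger99}: a sample of a $k$-edge-connected graph is much less likely to have \emph{three} components than to miss a fixed set of $k$ edges. We can therefore afford to reject all samples with three or more components. When the sample has exactly two components, the edges between them are precisely the edges whose addition makes it connected. This condition is monotone, so a monotone circuit can count those edges exactly and compare their number with $k$. A threshold gate over polynomially many independent tests then gives the correct answer on every input.

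\subsection{Hedges and verifiers}

In a hedgegraph the loss of one hedge can create many components, and the argument above fails. Following the idea of~\cite{gkp17}, we treat separately the hedges that merge many components and sample only from the others. Leaving a hedge out \emph{because} it merges many components is not a monotone operation. We replace it by a counting condition, in the manner of the pseudo-complements of Berkowitz~\cite{berkowitz82}. Pseudo-complements are valid only when a certain count is known exactly, and here it is not. We therefore try every value of the count and combine the outcomes into a numerical score, whose expectation separates positive from negative inputs. This reduces the number of components by a constant factor at polynomial cost, and $O(\log n)$ such reductions give Theorem~\ref{thm:hedge-ub}.

\subsection{Lower bounds from cliques}

Theorem~\ref{thm:hedge-lb} follows from a monotone projection of the dual of the clique function. As in the hardness proof of~\cite{jlmps23}, a solution is encoded by the few hedges that are left uncut. We use a prime number of vertices above each point of an $r$-dimensional cube, which makes room for an $r$-clique with only $2^r$ times polynomially many vertices. We then apply the following bound for the function $\CLIQUE_r$, which accepts the graphs containing a clique on $r$ vertices.

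\begin{theorem}[B\l asiok and Meierh\"ofer~\cite{bm25}]\label{thm:clique}
For sufficiently large $r\le N^{2/5}$, every monotone circuit for $\CLIQUE_r$ on $N$ vertices has size $N^{\Omega(r)}$.
\end{theorem}

The earlier bound of Cavalar, Kumar and Rossman~\cite{ckr22}, valid for $r\le N^{1/3-\varepsilon}$, would give Theorem~\ref{thm:hedge-lb} with a larger power of $\log n$ in the hypothesis.

\section{Cuts in graphs}

In this section we prove Theorem~\ref{thm:graph} and Corollary~\ref{cor:span}. The first subsection applies to all hedgegraphs and will be used again later. We abbreviate $Y\cup\{e\}$ to $Y+e$.

\subsection{Basic tools}

\begin{fact}\label{fact:blocks}
The following functions have small monotone circuits.
\begin{enumerate}
\item Every function $\mathbf 1[x_1+\dots+x_N\ge k]$ has a monotone formula of depth $O(\log N)$, and hence of size $N^{O(1)}$~\cite{aks83,valiant84}.
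\item Every function $\mathbf 1[w_1x_1+\dots+w_Nx_N\ge k]$ with nonnegative weights has a monotone circuit of size $N^{O(1)}$~\cite{bw06}.
\item The function $\CONN$ has a monotone circuit of size $(mn)^{O(1)}$ and depth $O(\log m+\log^2 n)$, by repeated squaring of the adjacency matrix.
\end{enumerate}
\end{fact}

For $t\ge0$, let $R_t\subseteq E$ contain each hedge $e$ independently with probability $1-\exp(-w_et)$.

\begin{lemma}\label{lem:derivative}
For every function $f:2^E\to\mathbb R$,
\[
\frac{d}{dt}\,\E f(R_t)=\E\sum_{e\in E}w_e\bigl(f(R_t+e)-f(R_t)\bigr).
\]
\end{lemma}
\begin{proof}
Put $p_e=1-\exp(-w_et)$. The partial derivative of $\E f(R_t)$ with respect to $p_e$ is $d_e:=\E[f(R_t+e)-f(R_t\setminus\{e\})]$. We have $dp_e/dt=w_e(1-p_e)$ and $\E[f(R_t+e)-f(R_t)]=(1-p_e)d_e$. The chain rule gives the claim.
\end{proof}

Define the \emph{gain} of a hedge $e$ over a set $Y\subseteq E$ by
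\[
g(Y,e):=\kappa(Y)-\kappa(Y+e).
\]
The rank function of a graphic matroid is submodular, so
\begin{equation}\label{eq:submodular}
g(Y',e)\le g(Y,e)\qquad\text{whenever }Y\subseteq Y'.
\end{equation}

\begin{lemma}\label{lem:gain}
If $\lambda(X)\ge k$ and $\kappa(Y)\ge2$, then
\[
\sum_{e\in X}w_e\,g(Y,e)\ge\frac{k\,\kappa(Y)}2.
\]
\end{lemma}
\begin{proof}
Let $d(e)$ be the number of components of $Y$ that $e$ crosses. Every component is a cut, so $\sum_{e\in X}w_ed(e)\ge k\,\kappa(Y)$. When $e$ is added, these $d(e)$ components merge in groups of size at least two. Hence $g(Y,e)\ge d(e)/2$.
\end{proof}

\subsection{A single test}

For the rest of this section $\G$ is a graph, so every gain is $0$ or $1$. The next lemma is a form of the reliability estimates in~\cite{lp72,karger99}. We include its short proof.

\begin{lemma}\label{lem:three}
If $\lambda(X)\ge k$, then
\[
\Pr[\kappa(X\cap R_t)\ge3]\le\binom n3e^{-3kt/2}.
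\]
\end{lemma}
\begin{proof}
Let $f(R)=\binom{\kappa(X\cap R)}3$. Fix $R$ and write $c=\kappa(X\cap R)$. Each edge of $X$ joining two components of $X\cap R$ decreases $f$ by $\binom{c-1}2$, and no other edge changes $f$. For $c\ge2$, Lemma~\ref{lem:gain} gives
\[
\sum_{e\in E}w_e\bigl(f(R+e)-f(R)\bigr)\le-\frac{kc}2\binom{c-1}2=-\frac{3k}2f(R).
\]
For $c=1$ both sides vanish. Lemma~\ref{lem:derivative} now implies $\E f(R_t)\le\binom n3e^{-3kt/2}$. Finally, $f(R)\ge1$ whenever $\kappa(X\cap R)\ge3$.
\end{proof}

\begin{definition}
For $R\subseteq E$, the test $T_R$ accepts $X\subseteq E$ if
\[
\sum_{e\in X}w_e\cdot\CONN\bigl((X\cap R)+e\bigr)\ge k.
\]
\end{definition}

Thus $T_R$ is a weighted threshold of the $m$ monotone functions $x_e\land\CONN((X\cap R)+e)$, where $x_e$ is the input variable of the edge $e$.

\begin{lemma}\label{lem:test}
Let $R=R_t$ with $t=(6\ln n)/k$.
\begin{enumerate}
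\item If $\lambda(X)<k$, then $\Pr[T_R(X)=0]\ge n^{-6}$.
\item If $\lambda(X)\ge k$, then $\Pr[T_R(X)=0]\le n^{-6}/6$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, choose a cut $S$ for which $Z=X\cap\delta(S)$ has weight less than $k$. The set $R$ misses $Z$ with probability $\exp(-t\,w(Z))\ge n^{-6}$. In that case no edge of $X\cap R$ crosses $S$. An edge $e\in X$ can then make $X\cap R$ connected only if $e\in Z$, so the test rejects.

For the second part, suppose first that $X\cap R$ is connected. Then all edges of $X$ are counted, and $w(X)\ge\lambda(X)\ge k$. Suppose next that $X\cap R$ has two components $S$ and $V\setminus S$. Then all edges of $X\cap\delta(S)$ are counted, and their weight is at least $k$. So the test can reject only if $\kappa(X\cap R)\ge3$. By Lemma~\ref{lem:three}, this has probability at most $\binom n3n^{-9}\le n^{-6}/6$.
\end{proof}

\subsection{The circuit}

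It remains to repeat the test and to fix the random choices by a union bound, as in Adleman's argument~\cite{adleman78}.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Draw $M=8mn^6$ independent copies $R^1,\dots,R^M$ of the set in Lemma~\ref{lem:test}. The circuit accepts if fewer than $4m$ of the tests $T_{R^i}$ reject. Equivalently, at least $M-4m+1$ of them must accept, which is a monotone threshold condition.

Fix an input $X$. If $\lambda(X)<k$, the expected number of rejecting tests is at least $8m$. By the Chernoff bound, there are at most $4m$ of them with probability at most $e^{-m}$. If $\lambda(X)\ge k$, the expected number is at most $4m/3$. There are then at least $4m$ with probability at most $(e^2/27)^{4m/3}\le e^{-m}$. Since $2^me^{-m}<1$, some choice of $R^1,\dots,R^M$ gives the correct answer on all inputs.

The circuit uses $Mm$ copies of $\CONN$, each followed by one $\land$ gate, together with $M$ weighted thresholds and one unweighted threshold. Its size is polynomial by Fact~\ref{fact:blocks}. For unit weights both layers of thresholds are formulas of depth $O(\log(mn))$, which gives the bound on the depth.
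\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:span}]
We use three standard properties of monotone span programs~\cite{kw93}. Undirected $s$--$t$ connectivity has a program with one row per edge, over every field. The size of a program for $f\land f'$ or $f\lor f'$ is at most the sum of the sizes for $f$ and $f'$. Finally, a program over a finite field gives a perfect secret sharing scheme with one field element per row.

The function $X\mapsto\CONN((X\cap R)+e)$ is the connectivity function of the graph obtained from $(V,R+e)$ by contracting $e$. It is a conjunction of fewer than $n$ functions of $s$--$t$ connectivity, so it has a program of size at most $mn$. For unit weights, the rest of our circuit is a monotone formula of polynomial size in these functions and the variables $x_e$. The corollary follows.
\end{proof}

\section{Cuts in hedgegraphs}

We now prove Theorem~\ref{thm:hedge-ub}. All weights are equal to $1$, and we may assume that $k$ is an integer with $1\le k\le m$. For the induction we give the circuit a second input $Y$, to be thought of as the set of hedges already contracted.

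\begin{definition}
Call a pair $(X,Y)$ of subsets of $E$ \emph{separable} if there is a cut $S$ with $|X\cap\delta(S)|<k$ and $Y\cap\delta(S)=\emptyset$. For an integer $b\ge1$, a \emph{$b$-verifier} is a monotone circuit $F(X,Y)$ with the following properties.
\begin{enumerate}
\item[(S)] If $(X,Y)$ is separable, then $F(X,Y)=0$.
\item[(C)] If $\lambda(X)\ge k$ and $\kappa(Y)\le b$, then $F(X,Y)=1$.
\end{enumerate}
\end{definition}

Put $b^+:=b+\max\{1,\lfloor b/16\rfloor\}$. The main lemma of this section increases $b$ by a constant factor.

\begin{lemma}\label{lem:boost}
If there is a $b$-verifier of size $s\ge1$, then there is a $b^+$-verifier of size $m^{O(1)}s$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hedge-ub}]
A circuit for $\CONN(Y)$ is a $1$-verifier of size $(mn)^{O(1)}$. Since $b^+\ge33b/32$, after $O(\log n)$ applications of Lemma~\ref{lem:boost} we obtain an $n$-verifier $F$. Its size is $m^{O(\log n)}(mn)^{O(1)}$, which is $m^{O(\log n)}$ because $m\ge2$. Properties (S) and (C) give $F(X,\emptyset)=\CUT_{\G,k}(X)$.
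\end{proof}

\subsection{The score of a sample}

Fix a $b$-verifier $F$. For an input $(X,Y)$, a set $R\subseteq E$ and an integer $0\le\ell\le m$, define
\begin{align*}
U&:=\{e\in X: F(X,Y+e)=1\},\\
B_{R,\ell}&:=\{e\in X\cap R: |(U\cap R)\setminus\{e\}|\ge\ell\}.
\end{align*}
Membership in either set is a monotone function of $(X,Y)$. The \emph{score} of $R$ is
\[
\sigma_R(X,Y):=\max\Bigl(\{|U\cap R|\}\cup\{\ell+1: 0\le\ell\le m,\ F(X,Y\cup B_{R,\ell})=1\}\Bigr).
\]
It is an integer between $0$ and $m+1$. Its unary digits are computed by monotone circuits, because for $1\le a\le m+1$,
\begin{equation}\label{eq:unary}
\mathbf 1[\sigma_R\ge a]=\mathbf 1[|U\cap R|\ge a]\ \lor\bigvee_{\ell=a-1}^mF(X,Y\cup B_{R,\ell}).
\end{equation}
We say that $R$ is \emph{$p$-random} if it contains each hedge independently with probability $p$.

\begin{lemma}\label{lem:sound}
If $(X,Y)$ is separable and $R$ is $p$-random, then $\E\,\sigma_R(X,Y)\le p(k-1)$.
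\end{lemma}
\begin{proof}
Let $S$ be a cut witnessing separability, and put $Z=X\cap\delta(S)$. Since $|Z|\le k-1$, it is enough to prove that $\sigma_R\le|Z\cap R|$ for every $R$.

For every $B\subseteq X\setminus Z$, the same cut shows that $(X,Y\cup B)$ is separable. So by (S),
\begin{equation}\label{eq:reject}
F(X,Y\cup B)=0\qquad\text{for all }B\subseteq X\setminus Z.
\end{equation}
Taking $B=\{e\}$ shows that $U\subseteq Z$, and hence $|U\cap R|\le|Z\cap R|$.

Now let $\ell\ge|Z\cap R|$. Every $e\in Z\cap R$ satisfies
\[
|(U\cap R)\setminus\{e\}|\le|Z\cap R|-1<\ell,
\]
so $B_{R,\ell}\subseteq X\setminus Z$. By~\eqref{eq:reject}, such an $\ell$ does not contribute to the score. Every $\ell$ that does contribute therefore has $\ell+1\le|Z\cap R|$.
\end{proof}

For positive inputs we need to know that a sparse sample makes progress when no single hedge does. We state this now and prove it in Section~\ref{sec:progress}.

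\begin{lemma}\label{lem:progress}
Let $j\ge1$ be an integer, and let $X',Y\subseteq E$ satisfy $\lambda(X')\ge j$ and $\kappa(Y)\le b^+$. Suppose that $\kappa(Y+e)>b$ for every $e\in X'$. If $R$ is $\frac1{2j}$-random, then
\[
\Pr\bigl[\kappa(Y\cup(X'\cap R))\le b\bigr]\ge\frac12.
\]
\end{lemma}

For $1\le j\le k$, write $p_j=1/(2j)$.

\begin{lemma}\label{lem:complete}
If $\lambda(X)\ge k$ and $\kappa(Y)\le b^+$, then for some $1\le j\le k$ a $p_j$-random set $R$ satisfies $\E\,\sigma_R(X,Y)\ge p_jk$.
\end{lemma}
\begin{proof}
If $|U|\ge k$, any $j$ works, since $\sigma_R\ge|U\cap R|$. Otherwise put $j=k-|U|$ and $X'=X\setminus U$, so that $\lambda(X')\ge j$. Every $e\in X'$ has $F(X,Y+e)=0$, and therefore $\kappa(Y+e)>b$ by (C). Thus Lemma~\ref{lem:progress} applies.

For the particular value $\ell=|U\cap R|$ we have $B_{R,\ell}=X'\cap R$. Using (C) once more,
\[
\sigma_R\ge|U\cap R|+\mathbf 1\bigl[\kappa(Y\cup(X'\cap R))\le b\bigr].
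\]
Taking expectations gives $\E\,\sigma_R\ge p_j|U|+1/2=p_j(|U|+j)=p_jk$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Fix $j$, and draw $M=200m^5$ independent $p_j$-random sets $R^{j,1},\dots,R^{j,M}$. Scores lie in $[0,2m]$, and $p_j\ge1/(2m)$. By Hoeffding's inequality, for a fixed input the average of the $M$ scores differs from its expectation by more than $p_j/3$ with probability at most
\[
2\exp\Bigl(-\frac{M}{72m^4}\Bigr)<4^{-m}.
\]
There are $4^m$ inputs $(X,Y)$. So for each $j$ we can fix the sets in such a way that this difference is at most $p_j/3$ on every input.

Let $F^+$ accept $(X,Y)$ if, for at least one $j\in\{1,\dots,k\}$,
\begin{equation}\label{eq:accept}
\frac1M\sum_{i=1}^M\sigma_{R^{j,i}}(X,Y)\ge p_j\Bigl(k-\frac12\Bigr).
\end{equation}
If $(X,Y)$ is separable, then by Lemma~\ref{lem:sound} the left side is at most $p_j(k-2/3)$ for every $j$, and $F^+$ rejects. If $\lambda(X)\ge k$ and $\kappa(Y)\le b^+$, then by Lemma~\ref{lem:complete} it is at least $p_j(k-1/3)$ for some $j$, and $F^+$ accepts. Hence $F^+$ satisfies (S), and (C) with $b^+$ in place of $b$.

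Condition~\eqref{eq:accept} is an unweighted threshold of the unary digits~\eqref{eq:unary}, so $F^+$ is computed by a monotone circuit. We need $m$ copies of $F$ to compute $U$, and one further copy for each triple $(j,i,\ell)$. This makes $O(m^7)$ copies in total. By Fact~\ref{fact:blocks}, the remaining parts of the circuit use $m^{O(1)}$ gates.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:progress}}\label{sec:progress}

The set $X'$ is nonempty, so the hypothesis implies $\kappa(Y)>b\ge1$. Put $\Delta=\kappa(Y)-b$. Then
\begin{equation}\label{eq:small}
g(Y,e)<\Delta\qquad\text{for every }e\in X'.
\end{equation}
By Lemma~\ref{lem:gain}, some hedge of $X'$ has positive gain, so $\Delta\ge2$. Since $\Delta\le\max\{1,\lfloor b/16\rfloor\}$, it follows that $\Delta\le b/16$.

For $R\subseteq E$ define
\[
Y_R:=Y\cup(X'\cap R),\qquad D(R):=\kappa(Y)-\kappa(Y_R),\qquad f(R):=\min\{D(R),2\Delta\}.
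\]
Both $D$ and $f$ are nondecreasing in $R$. We have to show that $D(R)<\Delta$ with probability at most $1/2$.

Suppose that $D(R)<\Delta$, that is, $\kappa(Y_R)>b$. By~\eqref{eq:submodular} and~\eqref{eq:small}, adding one hedge $e\in X'$ to $R$ keeps $D$ below $2\Delta$. Hence $f(R+e)-f(R)=g(Y_R,e)$, and Lemma~\ref{lem:gain} gives
\[
\sum_{e\in E}\bigl(f(R+e)-f(R)\bigr)\ge\frac{jb}2.
\]
For all other $R$ this sum is nonnegative. By Lemma~\ref{lem:derivative},
\[
\frac d{dt}\,\E f(R_t)\ge\frac{jb}2\Pr[D(R_t)<\Delta].
\]

Choose $t_0$ with $1-e^{-t_0}=1/(2j)$. Then $R_{t_0}$ is $\frac1{2j}$-random and $t_0\ge1/(2j)$. The probability on the right is nonincreasing in $t$, and $0\le f\le2\Delta$. Integrating over $[0,t_0]$ therefore yields
\[
2\Delta\ge\frac{jb}2\,t_0\Pr[D(R_{t_0})<\Delta]\ge\frac b4\Pr[D(R_{t_0})<\Delta].
\]
The probability is thus at most $8\Delta/b\le1/2$. \qed

\section{The lower bound}

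Fix integers $r,N\ge2$, and let $A=\{0,\dots,N-1\}$. We construct a hedgegraph whose small cuts correspond to sequences in $A^r$.

\subsubsection*{The hedgegraph}

Choose a prime $q$ with $3r^2N^2<q\le6r^2N^2$. For $1\le i\le r$ and $u\in A$ put
\[
\phi_i(u):=u\,(1+2Ni).
\]
These are integers in $[0,2rN^2]$, so a sum of at most $r$ of them is less than $q-1$. Each $\phi_i$ is injective. Moreover, for $i<j$ the number
\begin{equation}\label{eq:sidon}
\phi_i(u)+\phi_j(v)=(u+v)+2N(iu+jv)
\end{equation}
determines the pair $(u,v)$. Indeed, $u+v<2N$, so it determines both $u+v$ and $iu+jv$.

The vertex set is $V=\{*\}\cup(\mathbb Z_q\times\{0,1\}^r)$. Write $\mathbf e_i$ for the $i$th unit vector of $\{0,1\}^r$, and let $k=r(N-1)+1$. There are three kinds of hedges.
\begin{enumerate}
\item For $1\le i\le r$ and $u\in A$, the \emph{shift} $h_{i,u}$ joins $(y,z)$ to $(y+\phi_i(u),z+\mathbf e_i)$, for all $y\in\mathbb Z_q$ and all $z$ with $z_i=0$.
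\item The \emph{anchor} joins $*$ to $(y,\mathbf 0)$ for every $y\ne0$, and to $(-1,z)$ for every $z$. We include $k$ copies of it.
\item For $i<j$ and $u,v\in A$, the \emph{probe} $h_{i,j,u,v}$ is the single pair joining $*$ to $(\phi_i(u)+\phi_j(v),\mathbf e_i+\mathbf e_j)$.
\end{enumerate}
Call this hedgegraph $\G_{r,N}$. It has at most $7r^2N^22^r$ vertices and at most $2rN+\binom r2N^2\le r^2N^2$ hedges.

\subsubsection*{Its small cuts}

A cut and its complement are crossed by the same hedges, so we consider only cuts that do not contain $*$. For $a\in A^r$ define
\[
S(a):=\Bigl\{\Bigl(\sum_{i=1}^rz_i\phi_i(a_i),\ z\Bigr):z\in\{0,1\}^r\Bigr\}.
\]
The anchor does not cross $S(a)$, because the sum is $0$ at $z=\mathbf 0$ and is never $-1$ modulo $q$. By~\eqref{eq:sidon}, the probe $h_{i,j,u,v}$ crosses $S(a)$ if and only if $(u,v)=(a_i,a_j)$.

\begin{lemma}\label{lem:sections}
Let $S$ be a cut that does not contain $*$ and is not crossed by the anchor. Then at least $r(N-1)$ shifts cross $S$. Equality holds if and only if $S=S(a)$ for some $a\in A^r$.
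\end{lemma}
\begin{proof}
Write $S_z=\{y:(y,z)\in S\}$. Since the anchor does not cross $S$, we have $S_{\mathbf 0}\subseteq\{0\}$, and $-1\notin S_z$ for every $z$. The shift $h_{i,u}$ does not cross $S$ exactly when
\begin{equation}\label{eq:shift}
S_{z+\mathbf e_i}=S_z+\phi_i(u)\qquad\text{for all $z$ with }z_i=0.
\end{equation}

Suppose that, for some $i$, condition~\eqref{eq:shift} holds for two different values $u,u'$. Then every set $S_z$ is invariant under translation by $\phi_i(u)-\phi_i(u')$, which is nonzero in $\mathbb Z_q$. As $q$ is prime, each $S_z$ is empty or equal to $\mathbb Z_q$. The second case is impossible because $-1\notin S_z$. So $S$ is empty, a contradiction. Hence for each $i$ at least $N-1$ of the shifts $h_{i,u}$ cross $S$, which proves the inequality.

If equality holds, then for each $i$ condition~\eqref{eq:shift} holds for one value $u=a_i$. This gives $S_z=S_{\mathbf 0}+\sum_iz_i\phi_i(a_i)$ for all $z$. Since $S$ is nonempty, $S_{\mathbf 0}=\{0\}$ and $S=S(a)$. Conversely, none of the $r$ shifts $h_{i,a_i}$ crosses $S(a)$, so equality holds for $S(a)$.
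\end{proof}

\subsubsection*{The reduction}

\begin{lemma}\label{lem:projection}
If $\CUT_{\G_{r,N},k}$ has a monotone circuit of size $s$, then so does $\CLIQUE_r$ on $N$ vertices.
\end{lemma}
\begin{proof}
Let $x=(x_{uv})$ describe a graph on the vertex set $A$. In the given circuit, set the variables of all shifts and anchors to $1$. Replace the variable of the probe $h_{i,j,u,v}$ by $x_{uv}$ if $u\ne v$, and by $1$ if $u=v$.

A cut of value less than $k$ cannot be crossed by the anchor, which has $k$ copies. By Lemma~\ref{lem:sections}, a cut therefore has value less than $k$ if and only if it is some $S(a)$ and all the probes $h_{i,j,a_i,a_j}$ are absent. This says exactly that $a_1,\dots,a_r$ are distinct and form an independent set in $x$.

The resulting circuit thus computes the function $f(x)$ that accepts when $x$ has no independent set of size $r$. Exchanging $\land$ with $\lor$, and $0$ with $1$, gives a monotone circuit of the same size for $\lnot f(\lnot x)=\CLIQUE_r(x)$.
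\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hedge-lb}]
Take $r=\lfloor(\log n)/3\rfloor$ and $N=\lfloor\sqrt m/r\rfloor$. Then $\G_{r,N}$ has at most $m$ hedges. It has at most $7m2^r\le7n^{5/6}\le n$ vertices when $n$ is large.

Since $m\ge\log^7n$, we have $r\le m^{1/7}/3$. Consequently $N\ge m^{5/14}$ and $r\le N^{2/5}$. By Lemma~\ref{lem:projection} and Theorem~\ref{thm:clique}, every monotone circuit for $\CUT_{\G_{r,N},k}$ has size
\[
N^{\Omega(r)}=m^{\Omega(\log n)}.\qedhere
\]
\end{proof}

\end{document}
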